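# A conformally invariant sphere theorem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed simply connected manifold of dimension $n\ge5$ is diffeomorphic to the standard sphere if the $L^{n/2}$ norm of its Weyl tensor is small relative to its Yamabe constant. Nothing is assumed about the Ricci tensor. For arbitrary fundamental group, the manifold is the conformal infinity of an almost hyperbolic orbifold.

## 1. Introduction

Let $(M^n,g)$ be closed and connected, with scalar curvature $R$, Weyl tensor $W$ and Yamabe constant $Y>0$. Both $Y$ and $\|W\|_{L^{n/2}}$ are conformal invariants. We ask what smallness of $\|W\|_{L^{n/2}}/Y$ implies about $M$.

### Previous results

* **Conformally flat manifolds.** If $W=0$ and $M$ is simply connected, it is a sphere (Kuiper [K]). If $W=0$ and $Y>0$, it is covered by a domain in $S^n$ and its low higher homotopy groups vanish (Schoen–Yau [SY]).
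* **Dimension four.** Following Gursky [G], Chang–Gursky–Yang [CGY] proved a sharp conformally invariant sphere theorem. Chen–Zhu [CZ] classified the manifolds with $\|W\|_{L^2}/Y$ below a sharp constant. These proofs use the Gauss–Bonnet formula or the description of isotropic curvature by $R$ and $W$, both special to dimension four.
* **Higher dimensions.** The sphere theorems of Hebey–Vaugon [HV] and Chen–Wei–Ye [CWY] also require the traceless Ricci tensor to be small. E. Chen's theorem [C] for asymptotically flat manifolds, which was motivated by Gursky's result, requires the full curvature tensor to be small. So do its extensions (see [CM]). Other results assume additional integral curvature bounds [A] or an equation such as $\operatorname{div}W=0$ [T].

To my knowledge, no sphere theorem under Weyl pinching alone was known in any dimension $n\ge5$.

### New results

**Theorem A.** *For each $n\ge5$ there is $\varepsilon_n>0$ with the following property. Suppose that $Y>0$ and*
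$$\|W\|_{L^{n/2}}\le\varepsilon_nY .$$

1. *If $\pi_1(M)$ is finite, then $M$ is diffeomorphic to a spherical space form. In particular, if $M$ is simply connected, it is diffeomorphic to the standard $S^n$.*
2. *In general, the universal cover of $M$ is diffeomorphic to a domain in $S^n$, the group $\pi_1(M)$ is word hyperbolic, and $\pi_k(M)=0$ for $2\le k<n/2$.*

*The same conclusions hold if $R>0$ and $\max|W|\le\varepsilon_n\min R$.*

This follows from a filling theorem.

**Theorem B.** *For $n\ge5$ and $\eta_0>0$ there is $\varepsilon>0$ such that if*
$$R\ge1,\qquad |W|\le\varepsilon R^{2/5},\tag{$*$}$$
*then $(M,[g])$ is the conformal infinity of a complete, conformally compact Riemannian orbifold with $|\sec+1|\le\eta_0$.*

For simply connected manifolds we also obtain the topological conclusion of [C] without any hypothesis on the traceless Ricci tensor.

**Corollary C.** *Let $(N^n,g)$, $n\ge5$, be simply connected and asymptotically flat, with Sobolev constant $C_g$, as in [C]. If $\|W\|_{L^{n/2}}+\|R^-\|_{L^{n/2}}<\min(1,\varepsilon_n)/C_g$, then $N$ is diffeomorphic to $\mathbb R^n$.*

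The constants come from compactness arguments and are not explicit.

### Method

The products $S^{n-2}\times\Sigma$, with $\Sigma$ a hyperbolic surface of large injectivity radius, have $W=0$ and $R>0$. Thus the hypothesis does not make the traceless Ricci tensor small, and simple connectivity must enter globally. We use it through the Cartan–Hadamard theorem for the filling.

We construct the filling inward from infinity, one scale at a time. Positive scalar curvature shows that, from any point already constructed, the unconstructed region looks small (Sections 3–4). The bound on $W$ then reduces the holonomy errors by an arbitrarily large factor (Section 5). The filling can be extended to the next scale at the cost of a fixed factor (Section 6).

## 2. Preliminaries

Throughout,
$$n\ge5,\qquad m=\tfrac{n-2}2,\qquad \gamma=\tfrac65,\qquad\text{so that }1<\gamma<m .$$
Constants depend only on $n$ unless stated otherwise.

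**Lemma 1.** *If $Y>0$ and $\|W\|_{L^{n/2}}\le\varepsilon Y/4$, then some conformal metric satisfies $(*)$.*

*Proof.* We may assume $R>0$. Put $L=-\frac{4(n-1)}{n-2}\Delta+R$ and $q=2n/(n-2)$. Choose a smooth positive $f\ge|W/\varepsilon|^{n/2}$ with $\int f\le2^{-(n+2)/2}Y^{n/2}$.

Constant sub- and supersolutions give $w>0$ with $Lw=f/w$. Then $\|w\|_q\le a:=(Y^{-1}\int f)^{1/2}$. The operator $L^{-1}:L^{q'}\to L^q$ has norm at most $Y^{-1}$, and $Y^{-1}(2a)^{q-1}\le a$. Hence the increasing iteration $u_0=w$, $u_{j+1}=w+L^{-1}(u_j^{q-1})$ satisfies $\|u_j\|_q\le2a$.

Its limit $u\ge w$ solves $Lu=f/w+u^{q-1}$, and is smooth by the usual regularity theory at the critical exponent. The metric $\tilde g=u^{2/m}g$ has
$$\tilde R\ge1+fu^{-q}\ge1+(|\tilde W|_{\tilde g}/\varepsilon)^{n/2}.\qquad\square$$

From now on $M$ satisfies $(*)$.

### Partial fillings

Paths and homotopies in orbifolds are understood in the orbifold sense [BH, III.$\mathcal G$]. Let $X^{n+1}$ be a connected Riemannian orbifold, possibly incomplete, containing as a closed subset a *collar*
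$$\big(M\times(0,\rho_0],\ \rho^{-2}(d\rho^2+g)\big).$$
Define the *scale* by $s=\rho$ on the collar and $s=\rho_0e^{\operatorname{dist}(\cdot,\text{collar})}$ elsewhere. It is unchanged if $\rho_0$ is decreased, and $\log s$ is 1-Lipschitz. Let $\mathcal E$ be the curvature tensor of $X$ minus that of constant curvature $-1$.

We call $X$ a **$(\sigma,\eta)$-filling** if $\{\rho_0\le s\le\sigma\}$ is compact and
$$|\mathcal E|+|\nabla\mathcal E|\le\omega:=\eta s^\gamma\quad\text{on }\{s\le\sigma\}.$$
On the collar the left side is $O(\rho^2)$. Hence, for any $\eta$, the manifold $M\times(0,1)$ is a $(\sigma,\eta)$-filling when $\sigma$ is small enough, depending on $M$.

From every $y\in\{s\le\sigma\}$ there is an *optimal ray*, along which $s=s(y)e^{-t}$. It follows a shortest path to the collar and then continues vertically.

### Rolling

Let $\mathbb H$ be hyperbolic $(n+1)$-space with base point $o$. Let $\mathfrak g$ be the Lie algebra of its isometry group, identified with the conformal vector fields on $S^n$.

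For $x\in X$, let $\mathbb H_x$ be the hyperboloid in $T_xX\oplus\mathbb R$, with base point $o_x$. Its sphere at infinity is the unit sphere $S_x\subset T_xX$. Rolling without slipping along a path $\alpha$ from $x$ to $x'$ gives an isometry $P_\alpha:\mathbb H_x\to\mathbb H_{x'}$. This is parallel transport for a connection with curvature $\mathcal E$. Paths in $X$ develop into $\mathbb H_x$, and paths in $\mathbb H_x$ roll onto $X$.

We measure isometries by their matrix norms. Conjugation by an isometry that displaces the base point by $d$ enlarges norms in $\mathfrak g$ by at most $Ce^d$.

A *small triangle* is the image of a geodesic triangle in the unit ball of some $T_xX$, with the pulled-back metric. Degenerate triangles are allowed. No lower bound on the injectivity radius will be used.

### Superharmonic functions

On the round sphere $(S^n,h_0)$, *superharmonic* means lower semicontinuous with $L_0u\ge0$, where $L_0$ is the conformal Laplacian. Positive superharmonic functions satisfy
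$$\|u\|_{L^p}\le C_p\min u\quad\Big(p<\frac n{n-2}\Big),\qquad \int u^a|\nabla\log u|^2\le C_a(\min u)^a\quad(0<a<1).\tag{1}$$
The first inequality follows from Green's representation. The second follows by testing with $u^{a-1}$.

Let $b_\theta$ be the Busemann function of $\theta\in S^n$, with $b_\theta(o)=0$. If $\lambda^m\ge0$ is superharmonic and $\mu=L_0\lambda^m$, define, for $y\in\mathbb H$,
$$\lambda_y(\theta)=\lambda(\theta)e^{b_\theta(y)},\qquad \bar s(y)=\min_\theta\lambda_y(\theta),\qquad f(y)=\int e^{-mb_\theta(y)}\,d\mu(\theta).\tag{2}$$
By conformal covariance, $\lambda_y^m$ is superharmonic for the visual metric at $y$, and $f(y)$ is a constant times its mean. Therefore
$$C^{-1}\bar s^m\le f\le C\bar s^m.\tag{3}$$

## 3. The boundary seen from a point

For $y\in X$ and $\theta\in S_y$ put
$$\Lambda(t,\theta)=\frac{e^t\,s(\exp_yt\theta)}{s(y)},\qquad \Lambda(\theta)=\Lambda_y(\theta)=\lim_{t\to\infty}\Lambda(t,\theta).$$
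We assign the value $\infty$ once the ray leaves $\{s<\sigma\}$. The function $\Lambda(t,\theta)$ is nondecreasing in $t$, and an optimal ray shows that $\min\Lambda=1$.

Rays with $\Lambda<\infty$ end at a point $\pi_y(\theta)\in M$. Collar geodesics lie in hyperbolic half-planes over geodesics of $M$. It follows that $\{\Lambda<\infty\}$ is open and that $\Lambda$ and $\pi_y$ are smooth there. The sets $\{\Lambda\le T\}$ used below are compact.

**Lemma 2.** *Fix $T\ge10$, and let constants depend on $T$. Suppose that $10Ts(y)\le\sigma$ and that $\omega=\omega(y)$ is small.*

**(a)** *On $\{\Lambda<T\}$ we have $\pi_y^*g=\frac14s(y)^2\Lambda^2h$, where $|h-h_0|+|\nabla h|\le C\omega$.*

**(b)** *A geodesic $\alpha$ of length at most 1 from $y$ to $y'$ determines an embedding $\tau_\alpha:\{\Lambda_y<T/10\}\to S_{y'}$ with*
$$\pi_{y'}\tau_\alpha=\pi_y,\qquad \|\tau_\alpha-P_\alpha\|_{C^1}\le C\omega .$$
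*These maps satisfy the cocycle identity on small triangles, wherever they are defined.*

**(c)** *If $\Lambda(t,\theta)\le T$, then $\inf_{B(\theta,Ce^{-t})}\Lambda\le\Lambda(t,\theta)$.*

**(d)** *We have*
$$\int_{\{\Lambda\le T/2\}}\big(|\nabla\Lambda|^2+s(y)^2R\circ\pi_y\big)\le C,\qquad \int_{\{\Lambda\le T/2\}}|W_h|\le C\varepsilon s(y)^\gamma .$$

**(e)** *Take a sequence of such points, in fillings of possibly different manifolds, with $\omega\to0$. Pass to a subsequence along which $\min(\Lambda_i(t,\theta),T)$ converges locally uniformly. Let $\Lambda_\infty(\theta)$ be the limit of the resulting function as $t\to\infty$. Then $\Lambda_\infty^m$ is superharmonic with minimum 1. Moreover $\chi(\Lambda_i)\to\chi(\Lambda_\infty)$ in $W^{1,1}$ whenever $\chi$ is smooth and constant on $[T',\infty]$ for some $T'<T$.*

*Proof.* (a) On the star-shaped region $\Omega=\{\Lambda(t,\theta)\le T\}$ we have $|\mathcal E|+|\nabla\mathcal E|\le C\omega e^{-\gamma t}$. In a radially parallel frame the Jacobi equation is $J''=(I+E)J$, with $|E|\le C\omega e^{-\gamma t}$. The integral equation
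$$J(t)=\sinh t\,I+\int_0^t\sinh(t-t')E(t')J(t')\,dt'$$
shows that $J/\sinh t=I+O(\omega)$ and that this quotient converges.

Angular coordinate fields, and the connection form of the frame evaluated on them, have size $O(e^t)$. Hence $|\partial_\theta E|\le C\omega e^{(1-\gamma)t}$, which is integrable because $\gamma>1$. Differentiating the integral equation gives $\partial_\theta(J/\sinh t)=O(\omega)$. Finally $\pi_y^*g=\lim s^2J^{\mathsf T}J$, so we take $h=\lim J^{\mathsf T}J/\sinh^2t$.

(b) By (a), $\pi_y$ is a local diffeomorphism. We can therefore move the base point while keeping the endpoint of the ray fixed. During this motion $\log(s\Lambda)$ is a Busemann function, so $\Lambda$ changes by a factor at most $e^2<10$.

If the base point has velocity $V$, the direction has covariant derivative $J_-'(0)J_-(0)^{-1}V^\perp$, where
$$J_-(t)=e^{-t}I+\int_t^\infty\sinh(t'-t)E(t')J_-(t')\,dt'.$$
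As in (a), $J_-'(0)J_-(0)^{-1}+I$ and its $\theta$-derivative are $O(\omega)$. For $E=0$ this flow is $P_\alpha$, which proves the estimate. The cocycle identity follows by monodromy.

(c) We may assume $t\ge1+\log T$. Lift an optimal ray from $\exp_yt\theta$ to $T_yX$. The function $\Lambda(\cdot,\cdot)$ is nonincreasing along the lift, which therefore stays in $\Omega$. Since $\Lambda\ge1$, its radial coordinate after time $t'$ is at least $t+t'-\log T$. Its total angular displacement is thus at most $Ce^{-t}$. The limiting direction has the required property.

(d) Put $u=\Lambda^m$ and $c_n=\frac{n-2}{4(n-1)}$. On $\{\Lambda<T\}$,
$$-\Delta_hu+c_nR_hu=\tfrac{c_n}4s(y)^2(R\circ\pi_y)\,u^{1+2/m},\tag{4}$$
where $R_h=n(n-1)+\operatorname{div}O(\omega)+O(\omega)$ by (a). Testing with $(T^m-u)_+$ gives the first estimate. The second follows from $|W_h|\le C\varepsilon s(y)^2R^{2/5}$ and Hölder's inequality, since $2-\frac45=\gamma$.

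(e) Let $\varphi$ be smooth, concave and nondecreasing, equal to the identity up to $T'^m$, and constant near and above $T^m$. Put $v=\varphi(u)$, a smooth function on all of $S^n$. Equation (4) gives
$$-\operatorname{div}(a\nabla v)+c_nn(n-1)v\ge\operatorname{div}F-C\omega(1+|\nabla v|),\qquad |a-I|+|F|\le C\omega .\tag{5}$$
Here we used $u\varphi'\le\varphi$, and absorbed a term $O(\omega)|\varphi''||\nabla u|$ into $-\varphi''|\nabla u|^2$. The coefficients are extended trivially where $v$ is constant.

The test in (d) bounds $v_i$ in $H^1$. So $L_0v_i$ is a positive measure of bounded mass plus a term tending to zero in $H^{-1}$. A subsequence of $v_i$ therefore converges in $W^{1,1}$ to a superharmonic function $v_\infty$.

By (c) and monotonicity in $t$, the numbers $\inf_{B(\theta,\rho)}v_i$ tend to $\varphi(\Lambda_\infty(\theta)^m)$ when first $i\to\infty$ and then $\rho\to0$. The weak Harnack inequality [GT, Theorem 8.18], applied to (5), gives
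$$\frac1{|B_{2\rho}|}\int_{B_{2\rho}}\Big(v_i-\inf_{B_{4\rho}}v_i\Big)\le C\Big(\inf_{B_\rho}v_i-\inf_{B_{4\rho}}v_i+\rho\Big).$$
Taking the same limits identifies $v_\infty=\varphi(\Lambda_\infty^m)$ everywhere. This gives the convergence assertion, and letting $T'\uparrow T$ gives superharmonicity. A limit of optimal directions has $\Lambda_\infty=1$. $\square$

By (1), we can fix $T_0\ge10$ such that, when $T=T_0$, the set $\{\Lambda_\infty\le T_0/4\}$ always occupies more than half the sphere. Parts (d) and (e), together with $R\ge1$, give the following.

**Corollary 3.** *There is $s_*$ such that $s(y)\le s_*$ whenever $10T_0s(y)\le\sigma$ and $\omega(y)$ is small.* $\square$

## 4. Limits of partial fillings

The next result plays the role of the Schoen–Yau Liouville theorem.

**Proposition 4.** *There is $c_0>0$ with the following property. Let $X_i$ be $(\sigma_i,\eta_i)$-fillings with $\eta_i\sigma_i^\gamma\to0$. Suppose $\limsup s(x_i)/\sigma_i<c_0$, and identify $\mathbb H_{x_i}$ with $\mathbb H$. After passing to a subsequence, there is a superharmonic $\lambda^m\ge0$ such that, in the notation (2):*

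* *$\bar s(o)=\lim s(x_i)/\sigma_i$.*
* *Every Lipschitz path from $o$ in $\{\bar s<c_0\}$ rolls onto $X_i$ for large $i$, and $s/\sigma_i\to\bar s$ along it. This is uniform for paths of bounded length in a compact subset.*
* *At an endpoint $y$ with $0<10T\bar s(y)<c_0$, the limit in Lemma 2(e) is $\min(\lambda_y/\bar s(y),T)$.*

*Proof.* If $s(x_i)/\sigma_i\to0$, take $\lambda=0$. Otherwise assume that this ratio has a positive limit.

**Step 1: a limit manifold.** Roll paths from $o$ onto $X_i$, stopping when $s=\sigma_i$. By a diagonal argument, $s/\sigma_i$ converges along each path. Call a path admissible if the limit stays below 1.

Since $\mathcal E\to0$, paths that are homotopic through admissible paths roll to endpoints at distance $o(1)$. The homotopy classes form a hyperbolic manifold $Z$, with a local isometry $\operatorname{dev}:Z\to\mathbb H$ and a function $s:Z\to(0,1)$. The function $\log s$ is 1-Lipschitz, and paths lift to $Z$ as long as $s$ stays away from 1.

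Put $c_*=1/(100T_0)$. On $\{s<c_*\}$ the following hold.

1. Every point has an optimal ray.
2. Every hemisphere of directions at $y$ contains a ray along which $s\le T_0s(y)e^{-t}$.
3. The function $s^m$ is superharmonic, in the Euclidean sense, along horospheres.

The first two follow from Lemma 2(e) with $T=T_0$. For the third, use upper half-space coordinates $(z,r)$ with $y=(0,1)$. Comparing asymptotic rays from $y$ and from $(z,1)$ gives, for small $z$ and every $w\in\mathbb R^n$,
$$s(z,1)\le s(y)\Lambda_\infty(w)\frac{1+|z-w|^2}{1+|w|^2}.$$
Where $\Lambda_\infty(w)=T_0$ this inequality is immediate.

The function $u(w)=\big(\Lambda_\infty(w)/(1+|w|^2)\big)^m$ is Euclidean superharmonic. If $w_0$ is the endpoint of an optimal ray, then
$$s(z,1)^m\le s(y)^m(1+|w_0|^2)^m\,u(w_0+z),$$
with equality at $z=0$. If $w_0=\infty$, the constant $s(y)^m$ is such an upper barrier. This proves property 3.

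**Step 2: continuation along Brownian paths.** Fix upper half-space coordinates on $\mathbb H$. A *germ over $z$* is the germ at $r=0$ of a lift to $Z$ of the vertical ray $r\mapsto(z,r)$. Call it *good* if $s=O(r)$ along it.

Let $\mathbf z$ be a good germ over $z$, and let $B$ be Brownian motion from $z$. Lift $t\mapsto(B_t,r)$ starting at $\mathbf z(r)$. By property 3, $s^m$ is a supermartingale until $s$ reaches $c_*/8$. Thus
$$\Pr(\text{the lift reaches }s=c_*/8)\le\big(8s(\mathbf z(r))/c_*\big)^m=O(r^m).\tag{6}$$
Apply Borel–Cantelli to dyadic $r$. Almost surely the whole strip $\{(B_t,r):r\text{ small}\}$ lifts, and it carries $\mathbf z$ to a germ over $B_t$.

We claim that this germ depends only on the point $B_t$. Let $w$ be uniform in a ball, and let $\beta,\beta'$ be independent Brownian bridges on $[0,1]$, with arbitrary positive variances. Consider
$$B^\phi_t=z+t(w-z)+\cos\phi\,\beta_t+\sin\phi\,\beta'_t,\qquad0\le\phi\le\pi/2.$$
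Each of these paths has uniformly bounded density with respect to a Wiener measure, so it satisfies an $O(r^m)$ bound as in (6).

For each dyadic $r$, apply this bound to an $r^\gamma$-net of angles. The total failure probability is $O(r^{m-\gamma})$, which is summable. Paths for adjacent angles are at hyperbolic distance $O(r^{\gamma-1})$, with an almost surely finite constant. Hence, for all small $r$, the entire homotopy lifts. The germs obtained from $\beta$ and $\beta'$ therefore agree almost surely.

By independence, there is an almost everywhere defined map $\Sigma_{\mathbf z}$ such that the germ at any fixed time $t>0$ is almost surely $\Sigma_{\mathbf z}(B_t)$. This proves the claim.

The supermartingale inequality and Fatou's lemma show that $\Sigma_{\mathbf z}(w)$ is good for almost every $w$. The Markov property then gives $\Sigma_{\Sigma_{\mathbf z}(w)}=\Sigma_{\mathbf z}$ almost everywhere, for almost every $w$. Consequently, **two such maps that agree on a set of positive measure agree almost everywhere.**

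**Step 3: injectivity.** Suppose $s(y)<c_0$, and normalize $\operatorname{dev}y=(0,1)$ by a similarity. By property 2 there is $|z|\le1$ such that the vertical ray from the point $(z,1)$ near $y$ lifts, with $s\le Cs(y)r$. Let $\Sigma^y$ be the map associated with its germ.

The sum of (6) over dyadic $r\le1$ is at most $Cc_0^m$. Also, a hyperbolic ball about $(0,1)$ of any prescribed radius lifts at $y$ if $c_0$ is small. We can therefore choose $c_0$ so that, for 99% of the points $w$ in the unit ball, $\Sigma^y(w)$ is the germ of the lifted vertical ray from the point $(w,1)$ near $y$.

For nearby $y,y'$ these sets overlap in positive measure, so $\Sigma^y=\Sigma^{y'}$. Thus $\Sigma^y$ is constant on the component $Z_0$ of $\{s<c_0\}$ containing the base point. If two points of $Z_0$ have the same developed image, we obtain two lifts of one vertical ray with the same germ. The lifts coincide, and so do the points. Hence $\operatorname{dev}$ is injective on $Z_0$.

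**Step 4: the function $\lambda$.** Define $\tilde s=s$ on $\operatorname{dev}Z_0$ and $\tilde s=c_0$ elsewhere. By path lifting, $\log\tilde s$ is 1-Lipschitz on $\mathbb H$. Also $\tilde s^m$ is superharmonic on every horosphere.

In any half-space model, $(\tilde s(z,r)/r)^m$ increases as $r\downarrow0$ to a superharmonic function, which is finite somewhere by property 2. Therefore
$$\lambda(\theta)=\lim_{t\to\infty}e^t\tilde s(\exp_ot\theta)$$
has superharmonic $m$-th power. The corresponding limit from $y$ is $\lambda_y$. Monotonicity and optimal rays give $\tilde s=\min(\bar s,c_0)$. All the assertions follow. $\square$

We also need the topology of sublevel sets.

**Lemma 5.** *Let $f>0$ be smooth on a complete simply connected $(n+1)$-manifold with $-2\le\sec\le0$. Suppose that, for some $c>0$, at every point $\nabla^2f\le-cf$ on a subspace of dimension $\lceil n/2\rceil+1$. Then for $0\le k<n/2$, every map $S^k\to\{f\le a\}$ is null-homotopic in $\{f<3a\}$.*

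*The function $f$ in (2) satisfies this hypothesis with $c=m/(n+1)$, unless it vanishes identically.*

*Proof.* Choose a regular value $a'\in(a,2a)$ and a proper function $\psi\ge0$ with bounded Hessian. On $\{f>a'\}$ put
$$G=\sqrt{f-a'}+\delta\psi .$$
On the given subspaces $\nabla^2G\le-c\sqrt{a'}+C\delta$, which is negative for small $\delta$.

Fill the sphere by a ball in the ambient manifold. The part of the ball in $\{f\ge a'\}$ lies in a compact sublevel set of $G$. On this set, $-\nabla G$ strictly decreases $f$ in a thin band $\{a'<f\le a'+2\iota\}$, where $2\iota<a$. Perturb $G$ to be Morse there. All its critical points have index greater than $k+1$, so a perturbation of the ball misses their stable manifolds.

Cut off the field $-\nabla G$ below the level $a'+\iota$. Its flow fixes the sphere. Every point of the ball eventually enters $\{f<a'+2\iota\}$ and stays there. Compactness gives the required filling.

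For the last assertion we compute, as in Nayatani [N],
$$\nabla^2f=mf\big(\tfrac n2B-I\big),\qquad B=f^{-1}\int db_\theta\otimes db_\theta\,e^{-mb_\theta}\,d\mu .$$
Here $B\ge0$ has trace 1, so at most $\lfloor n/2\rfloor$ of its eigenvalues exceed $1/(\lfloor n/2\rfloor+1)$. $\square$

## 5. Improving the holonomy

By (1), fix $T_1$ such that $\{\lambda>\frac18T_1\min\lambda\}$ has less than half the measure of a spherical cap of radius 1, for every positive superharmonic $\lambda^m$. We use Lemma 2 with $T=100T_1$.

Let $\chi_y=\chi(\Lambda_y)$, where $\chi$ is a fixed cutoff equal to 1 below $T_1$ and to 0 above $2T_1$. For $v\in S_y$ put
$$\kappa(v)=\int_{B(v,1)}\big(|\nabla\chi_y|+\mathbf 1_{\{\chi_y<1\}}\big),\qquad \omega^\sharp(v)=\omega(y)\big(\kappa(v)+\omega(y)+\varepsilon/\eta\big).$$
Lemma 2(d) gives $\kappa\le C$. Unit vectors $v_1,v_2$ at the ends of a geodesic $\alpha$ are called *close* if $|\alpha|+|P_\alpha v_1-v_2|\le1/100$.

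**Lemma 6.** *At points where Lemma 2 applies, one can assign to close vectors an isometry $P^\sharp_{12}:\mathbb H_{y_1}\to\mathbb H_{y_2}$ with $|P^\sharp_{12}-P_\alpha|\le C\omega$. For pairwise close vectors at the vertices of a small triangle,*
$$|P^\sharp_{23}P^\sharp_{12}-P^\sharp_{13}|\le C\sum_{j=1}^3\omega^\sharp(v_j).$$

*Proof.* Work in stereographic coordinates centered at $v_1$. Write $U\equiv V$ if $U-V$ has norm at most $C\sum\omega^\sharp(v_j)$ in $H^{-l}$ on a cap about $v_1$. The index $l=l(n)$ may increase, and the cap may shrink, finitely many times. The radius of the cap stays at least $1/4$.

Write the metric $h$ at $y_j$ as a multiple of $h_0(I+k_j)$, with $k_j$ trace free, and put $K_j=\chi_{y_j}k_j$. Let $W'$ be the linearized Weyl operator at the Euclidean metric. By Lemma 2(a),
$$W(I+k_1)=W'(k_1)+\partial O(\omega^2)+O(\omega^2).$$
Pair this with $\chi_{y_1}$ times a test tensor, and integrate by parts once. Terms containing $\nabla\chi_{y_1}$ cost $C\omega\kappa(v_1)$. With Lemma 2(d), we get $W'(K_1)\equiv0$.

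Let $\mathcal D\xi$ be the trace-free part of the Lie derivative of the metric along $\xi$. We claim that there is a vector field $\xi_1$, of norm $O(\omega)$ in $H^{-l}$, with
$$K_1\equiv\mathcal D\xi_1.\tag{7}$$
Let $A'$ be the linearized Schouten tensor of $K_1$. The Bianchi identity $\operatorname{div}W'=(n-3)dA'$ gives $dA'\equiv0$. Two applications of the Poincaré lemma give $A'\equiv\nabla^2\phi$. The linearized Riemann tensor of $K_1+2\phi I$ is then $\equiv0$. Saint-Venant's argument, which again uses only the Poincaré lemma, gives (7).

Here we use linear Poincaré operators on a ball that are bounded on Sobolev spaces of every order [CMc]. By averaging, we take the resulting operator $K_1\mapsto\xi_1$ to be $O(n)$-equivariant. Thus $\xi_j$ depends only on $v_j$.

Put $\zeta_{12}=\chi_{y_1}(P_{12}^{-1}\tau_{12}-\mathrm{id})$. The map $\tau_{12}$ is conformal between the two metrics $h$, so Lemma 2(b) gives
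$$\mathcal D\zeta_{12}=K_1-\chi_{y_1}\tau_{12}^*k_2+O(\omega^2+\omega|\nabla\chi_{y_1}|).$$
For any tensor field $V=O(\omega)$, changing variables in a test pairing gives
$$\chi_{y_1}\tau_{12}^*V\equiv P_{12}^*V.\tag{8}$$
Indeed, the two maps differ by $O(\omega)$ in $C^1$ outside exceptional sets of measure $O(\kappa(v_1)+\kappa(v_2))$. It follows that $\mathcal D(\zeta_{12}+P_{12}^*\xi_2-\xi_1)\equiv0$.

Third derivatives of a vector field are linear combinations of second derivatives of its image under $\mathcal D$, and $\ker\mathcal D=\mathfrak g$. A fixed equivariant projection therefore gives $\xi_{12}\in\mathfrak g$ with
$$\xi_{12}\equiv\zeta_{12}+P_{12}^*\xi_2-\xi_1,\qquad|\xi_{12}|\le C\omega .$$
Define $P^\sharp_{12}=P_{12}\exp\xi_{12}$. The identity $\tau_{23}\tau_{12}=\tau_{13}$ and (8) imply
$$\log(P_{13}^{-1}P_{23}P_{12})\equiv\zeta_{13}-P_{12}^*\zeta_{23}-\zeta_{12}\equiv\xi_{13}-P_{12}^*\xi_{23}-\xi_{12}.$$
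All norms on $\mathfrak g$ are equivalent, and the quadratic terms are $O(\omega^2)$. The lemma follows. $\square$

Now fix a large number $D$ and put $r=e^{-D}$. For $\theta\in S_x$, let $v_x(\theta)$ be the tangent vector at time $D$ of the ray in direction $\theta$.

**Lemma 7.** *For every $\delta>0$ there are $T_2,c_1,C$, independent of $D$, with the following property. Suppose that $s(x)\le c_1\sigma$ and that $\omega=\omega(x)$ is small, depending on $D$. Let $\mathcal B_x$ be the set of directions along which $s$ exceeds $T_2s(x)$ by time $D$. Then $\mathcal B_x$ is covered by balls with $\sum\rho_j^{n-2}\le\delta$, and*
$$\int_{S_x\setminus\mathcal B_x}\omega^\sharp(v_x(\theta))\,d\theta\le C\big(r^{2+\gamma}+\omega+\varepsilon/\eta\big)\omega.\tag{9}$$

*Proof.* We will take $c_1<c_0/(100TT_2)$. Consider any sequence with $\omega\to0$, decrease $\sigma$ to $s(x)/c_1$, and apply Proposition 4. It suffices to prove the corresponding strict estimates in the limit. Multiply $\lambda$ by a constant so that $\bar s(o)=1$.

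By (1), $\int\lambda^{9/4}\le C$, because $9/4<n/2$. Suppose $\bar s\ge T_2/10$ at time $j\in\mathbb N$ on the ray to $\theta$. Then $\lambda\ge cT_2e^j$ on $B(\theta,e^{-j})$. These directions are therefore covered by $Ce^{nj}(T_2e^j)^{-9/4}$ balls of radius $Ce^{-j}$. Summing gives
$$\sum\rho_j^{n-2}\le CT_2^{-9/4}\sum_{j\ge0}e^{-j/4},$$
which is less than $\delta$ for large $T_2$.

For (9), only the term containing $\kappa$ needs proof. Let $y=\exp_oD\theta$. The cap $B(v,1)$ at $y$ corresponds to a ball $Q_\theta\subset S^n$ of radius comparable to $r$. On this cap
$$\lambda_y=\frac{\lambda}{\cosh D+\sinh D\cos\angle(\cdot,v)}\in[r\lambda,2r\lambda].$$
Put $F=\log(r\lambda/\bar s(y))$. By the choice of $T_1$, we have $F\le\log(T_1/8)$ on half the cap. On the other hand, $F\ge\log(T_1/2)$ wherever $\lambda_y\ge T_1\bar s(y)$. Poincaré's inequality bounds the measure of the latter set by $C\int|\nabla F|^2$. On that set $|\nabla\chi_y|\le C(1+|\nabla F|)$. Lemma 2(e) and Cauchy–Schwarz now give
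$$\limsup_i\kappa_i\le C\int_{B(v,1)}|\nabla F|^2\le Cr^{2-n}\int_{Q_\theta}|\nabla\log\lambda|^2 .$$

Also $\bar s(y)\le2r\lambda$ on $Q_\theta$. Multiply by $\bar s(y)^\gamma$ and integrate in $\theta$, using $\kappa_i\le C$ to pass to the limit. The result is at most
$$Cr^{2+\gamma}\int_{S^n}\lambda^\gamma|\nabla\log\lambda|^2\le Cr^{2+\gamma},$$
by (1) and $\gamma<m$. $\square$

A *short segment* is a geodesic of length at most $10^{-3}$ whose endpoints are regular points of the orbifold.

**Proposition 8.** *There is $c_1>0$ with the following property. Given $\vartheta>0$, suppose that $\eta\sigma^\gamma$ and $\varepsilon/\eta$ are small enough. Then short segments in $\{s\le c_1\sigma\}$ can be assigned isometries $P'_\alpha$ such that*
$$|P'_\alpha-P_\alpha|\le C_\vartheta\omega,\qquad |P'_{23}P'_{12}-P'_{13}|\le\vartheta\omega$$
*on small triangles. Moreover $|P'_\alpha-P_\alpha|=o(\omega)$ as $s\to0$.*

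*Proof.* Fix a small dimensional $\delta$ in Lemma 7, and put
$$\Theta=\big(r^{\gamma-1}+r^{-3}(\omega+\varepsilon/\eta)\big)\omega .$$
We will obtain triangle errors at most $C\Theta$. This suffices: since $\gamma>1$, we first choose $r$ small, and then $\omega$ and $\varepsilon/\eta$ small.

**Frames on a distant sphere.** Let $\nu=\lceil C_1/r\rceil$, with $C_1$ a large constant. Given a pole $\theta_0\in S_x$, divide the shortest arc from $\theta_0$ to $\theta$ into $\nu$ equal pieces, with vertices $\theta_j$. Put
$$F_x(\theta)=\sum_{j=0}^\nu\omega^\sharp(v_x(\theta_j)),$$
omitting terms with $\theta_j\in\mathcal B_x$. Let $\mathcal S_x$ be the union of $B(-\theta_0,\delta)$ and all meridians from $\theta_0$ that meet $\mathcal B_x$.

If $\theta_0$ and $\theta$ are independent and uniform, then each $\theta_j$ is uniform. The meridians meeting a ball of radius $\rho$ at distance $d$ from the pole have $(n-1)$-dimensional Hausdorff content at most $C(\rho/\sin d)^{n-2}$. Averaging over the pole, we can fix it so that
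$$\int F_x\le Cr^2\Theta,\qquad\mathcal H^{n-1}_\infty(\mathcal S_x)\le C\delta.\tag{10}$$

For $\theta\notin\mathcal S_x$, define $\Psi_x(\theta)$ by rolling along the ray $\theta_0$ for time $D$, and then applying $P^\sharp$ successively along the vectors $v_x(\theta_j)$. It differs from rolling along the ray $\theta$ by at most $C_r\omega$.

If $\theta,\theta'\notin\mathcal S_x$ and $|\theta-\theta'|\le10/\nu$, then
$$\big|\Psi_x(\theta')^{-1}P^\sharp\,\Psi_x(\theta)-I\big|\le Cr^{-1}\big(F_x(\theta)+F_x(\theta')\big).\tag{11}$$
To see this, divide the strip between the two meridians into $2\nu$ triangles and apply Lemma 6. Conjugating each error back to $x$ costs a factor $Ce^D=Cr^{-1}$.

**Comparison of two points.** Let $\alpha$ be a short segment from $x$ to $x'$. Suppose $\theta\notin\mathcal S_x\cup P_\alpha^{-1}\mathcal S_{x'}$. The vectors $v_x(\theta)$ and $v_{x'}(P_\alpha\theta)$ are close when $\omega$ is small, because in hyperbolic space the two rays are asymptotic. Define
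$$Q_\alpha(\theta)=\Psi_{x'}(P_\alpha\theta)^{-1}P^\sharp\,\Psi_x(\theta).$$

Choose $\theta,\theta'$ independently and uniformly. By (10), the arc joining them misses the excluded set with probability at least $1-C\delta$. Divide this arc into $\nu$ pieces. Estimate the change of $Q_\alpha$ on each piece by (11), at both $x$ and $x'$, and by Lemma 6 for the intervening quadrilateral. On the event that the arc misses the excluded set, the total change has expectation at most
$$C\nu r^{-1}\Big(\int F_x+\int F_{x'}\Big)\le C\Theta .$$
By Markov's inequality and Fubini's theorem, some value $P'_\alpha$ of $Q_\alpha$ satisfies
$$|Q_\alpha(\theta)-P'_\alpha|\le C\Theta\quad\text{for 99\% of the directions }\theta.\tag{12}$$

For a small triangle, choose $\theta$ so that (12) applies to $Q_{12}(\theta)$, $Q_{23}(P_{12}\theta)$ and $Q_{13}(\theta)$. By (10), we may also require the relevant values of $F$ to be at most $Cr^2\Theta$. The directions $P_{23}P_{12}\theta$ and $P_{13}\theta$ differ by $O(\omega)$. Lemma 6 and (11) then give $|P'_{23}P'_{12}-P'_{13}|\le C\Theta$.

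The bound $|P'-P|\le C_r\omega$ uses only the curvature bound and Lemma 2(a),(b). Deep in the collar these hold with $\omega$ replaced by $O(s^2)=o(\omega)$. This gives the last assertion. $\square$

## 6. Enlarging the filling

We first turn approximate transition maps into exact ones. Averaging embedded charts is a familiar device; compare [FIKLN]. The weights below allow arbitrarily many short loops. Write $B_t=B(o,t)\subset\mathbb H$.

Suppose we are given a countable set of *nodes*, and *arrows* $a:v\to w$, finitely many at each node. Each arrow has a label $\ell_a\in\operatorname{Isom}\mathbb H$ and a length $|a|=d(o,\ell_ao)\le100$. Assume the following.

* There are identity arrows, labelled by the identity. Arrows of length at most 99 have inverses.
* Consecutive arrows have a product $ba$ whenever $d(o,\ell_b\ell_ao)\le99$. Products are associative whenever defined.
* Arrows between distinct nodes have length at least 1.
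* Each node has a smooth metric $g_v$ on $B_{50}$, and each arrow has a smooth map $\tau_a:B_{50}\to\mathbb H$. For $a:v\to w$,
$$\|g_v-g_{\mathbb H}\|_{C^{10}}+\|\tau_a-\ell_a\|_{C^{10}}+|\ell_{ba}-\ell_b\ell_a|\le e_v,\qquad C^{-1}\le e_v/e_w\le C.$$

**Lemma 9.** *If the $e_v$ are small, the copies of $B_4$ glue to a Riemannian orbifold. Its transition maps and metric are $Ce_v$-close in $C^3$ to $\tau_a$ and $g_v$. They are unchanged at a node if the maps at it and at all adjacent nodes are isometries satisfying the exact cocycle identity.*

*Proof.* Let $N_w$ be the number of arrows $w\to w$ of length at most 1. Fix $v$ and consider arrows $a:v\to w(a)$ of length at most 40.

If $\ell_a^{-1}o$ and $\ell_{a'}^{-1}o$ are within distance $1/2$, then $a'a^{-1}$ has length less than 1. So the two arrows have the same target $w$. A ball of radius $1/4$ therefore contains at most $N_w$ of these positions, and
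$$\sum_aN_{w(a)}^{-1}\le C.$$

Choose a cutoff $\beta$ equal to 1 on $B_7$ and supported in $B_8$. Choose a smooth map $j:\mathbb H\to\mathbb R^{n+1}$ that is supported in $B_{13}$ and embeds $\overline B_{12}$. For $x\in B_{10}$ define
$$\Phi_v(x)=\Big(N_{w(a)}^{-1/2}\big(\beta(\tau_ax),\,j(\tau_ax)\big)\Big)_a .$$
This map into Euclidean space has uniformly bounded derivatives up to order 10. The $N_v$ short loops at $v$ make it uniformly bi-Lipschitz. Its image therefore has a nearest point projection on a tubular neighborhood of uniform size, away from the edge.

Fix $x_0\in B_5$. Retain only the $\beta$-coordinates with $\tau_ax_0\in B_9$ and the $j$-coordinates with $\tau_ax_0\in B_{14}$. For each $a:v\to w$ with $\tau_ax_0\in B_9$, composition of arrows identifies these with coordinates at $w$. Near $x_0$, both $\Phi_v$ and $\Phi_w\tau_a$ take values in the retained subspace, and they differ by $O(e_v)$.

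Let $\Pi_a$ be the projection onto the image of $\Phi_w$, and let $\xi_a$ be the $\beta$-coordinate of $\xi$ indexed by $a$. Near $\Phi_v(x_0)$ put
$$\Pi(\xi)=\frac{\sum_a\xi_a^2\,\Pi_a(\xi)}{\sum_a\xi_a^2}.$$
The denominator is bounded below. Thus $\Pi$ is $O(e_v)$-close in $C^7$ to the projection onto the image of $\Phi_v$, with constants independent of the number of coordinates.

Impose the condition that $\xi-\Pi(\xi)$ lie in the spectral subspace of $D\Pi(\xi)$ belonging to the eigenvalues near 1. By the implicit function theorem in the normal directions, the solutions form a normal graph $\Phi'_v$ over $\Phi_v$, of size $O(e_v)$ in $C^6$.

This condition is invariant under the identifications of coordinates. It is also unaffected by adding unused coordinates, since the spectral subspace lies in the range of $D\Pi$. Hence $\tau'_a=(\Phi'_w)^{-1}\Phi'_v$ satisfies the exact cocycle identity. The metric
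$$\frac{\sum_a\xi_a^2\,(\Phi_{w(a)}^{-1}\Pi_a)^*g_{w(a)}}{\sum_a\xi_a^2}$$
on these graphs is invariant too.

On the balls $B_4$ we obtain an étale groupoid. It is proper because each ball has finitely many transitions, all defined on larger sets. Its effective quotient is the required orbifold. If the original data are exact, all the $\Pi_a$ coincide and nothing changes. $\square$

We now construct the nodes and arrows. Fix dimensional constants
$$0<a_1\ll a_2\ll a_3\ll\min(c_0,c_1),\qquad D_0=2\log(60/a_1).$$
Each successive ratio is at least $e^{200}$ and is large enough for the uses of (3) and Lemma 5 below.

A *chain* is a concatenation of short segments in $\{s<a_2\sigma\}$. A closed chain has *area at most $A$* if it bounds a disc made of at most $A$ small triangles, with short sides, in $\{s<a_3\sigma\}$.

**Lemma 10.** *There are dimensional constants $N,A$ with the following properties when $\eta\sigma^\gamma$ is small.*

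**(a)** *Suppose a chain of at most $2N$ segments has endpoints in $\{s\le a_1\sigma\}$, and its developed endpoints are at distance at most $2D_0+101$. Then it cobounds a disc of area at most $A$ with a chain of at most $N$ segments. If the distance is at most 101, the second chain can be taken to be a geodesic.*

**(b)** *Fix $A'$, on which the required smallness may depend. A closed chain of at most $10N$ segments and area at most $A'$ has area at most $A$.*

*Proof.* The functions $f$ in (2) with $f(o)$ bounded form a compact family, by weak compactness of measures. Lemma 5 with $k=0$ therefore gives a uniform $N$ with the following property. Two points of $\{\bar s\le a_1\}$ at distance at most $2D_0+101$ are joined in $\{\bar s<a_2/2\}$ by a polygon with at most $N$ sides, each of length at most $10^{-3}/2$. Take $N\ge10^6$. The same argument with $k=1$ gives a uniform bound for triangulated fillings, in $\{\bar s<a_3/2\}$, of loops of at most $10N$ short segments in $\{\bar s\le a_2\}$. Choose $A$ large enough to allow these fillings to have mesh at most $10^{-3}/2$, together with the degenerate triangles needed to subdivide the boundary.

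Suppose (b) fails along a sequence with $\eta_i\sigma_i^\gamma\to0$. Develop the given discs $\Delta_i$ along radial paths and apply Proposition 4. The developments converge to a disc $\Delta$ in $\{\bar s\le a_3\}$. Its boundary has one of the uniform fillings $\Delta'$ just described.

Since $2<n/2$, Lemma 5 with $k=2$ gives a Lipschitz homotopy from $\Delta$ to $\Delta'$ in $\{\bar s<c_0\}$, fixing the boundary. Roll each track of this homotopy onto $X_i$, starting at the corresponding point of $\Delta_i$. This gives discs with exactly the original boundaries, which converge to $\Delta'$ in exponential charts. Straighten their triangles, perturbing vertices to regular points. The resulting area is at most $A$, a contradiction.

For (a), argue in the same way. By Lemma 5, the limiting path is homotopic in $\{\bar s<a_3/2\}$ to one of the uniform polygons, or to the geodesic when the distance is at most 101. Roll this homotopy onto $X_i$ and straighten. Its area is bounded along the sequence, and (b) reduces the bound to $A$. $\square$

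**Proposition 11.** *If $\eta\sigma^\gamma$ and $\varepsilon/\eta$ are smaller than a dimensional constant, then a manifold with a $(\sigma,\eta)$-filling has a $(2\sigma,\eta)$-filling.*

*Proof.* Take $P'$ from Proposition 8, with $\vartheta$ to be chosen. Constants $C$ below do not depend on $\vartheta$.

**Nodes and arrows.** A *candidate* is a pair $(x,p)$, with $x$ regular and $p\in\mathbb H_x$, of one of two kinds:

* *old:* $s(x)\le a_1\sigma$ and $p=o_x$;
* *new:* $a_1\sigma/10\le s(x)\le a_1\sigma$ and $d(o_x,p)\le D_0$.

For each candidate choose an isometry $(\mathbb H_x,p)\cong(\mathbb H,o)$.

Two chains from $x$ to $x'$, each with at most $N$ segments, are *equivalent* if they cobound a disc of area at most $A$. By Lemma 10(b), with $A'=100(A+N)$, this is an equivalence relation. There are finitely many classes, by compactness, since sufficiently close chains are equivalent.

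Choose a representative of each class, using the empty chain for the identity. The class is an *arrow* $(x,p)\to(x',p')$ if the product of the maps $P'$ along the representative sends $p$ within distance 100 of $p'$. That product is its label.

Lemma 10(a) defines products of arrows, and (b) makes them well defined and associative. Since $N,A,D_0$ are dimensional constants, Proposition 8 gives
$$|\ell_{ba}-\ell_b\ell_a|\le e_{(x,p)}:=C\vartheta\,\omega(x).$$

Choose a maximal set of old candidates with no arrow of length less than 1 between distinct members. Extend it to a maximal such set among all candidates. These are the nodes. Every candidate is joined to a node by an arrow of length less than $1.1$, and every old candidate is so joined to an old node. Only finitely many nodes lie above any positive scale.

For nodes sufficiently deep in the collar, let $g_v$ and $\tau_a$ be the actual metrics and transitions in exponential charts. Their errors are $o(\omega)$, by the last assertion of Proposition 8. Everywhere else take $g_v=g_{\mathbb H}$ and $\tau_a=\ell_a$.

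Lemma 9 produces an orbifold containing a collar $M\times(0,\rho]$. Let $X'$ be the component containing this collar, with scale $s'$ and curvature error $\mathcal E'$. On the chart of $(x,p)$,
$$|\mathcal E'|+|\nabla\mathcal E'|\le C\vartheta\eta\,s(x)^\gamma.\tag{13}$$

**The new scale.** Let $c(t)$ be a unit speed path in $X'$ starting on $M\times\{\rho\}$. We claim that, as long as $\rho e^t\le3\sigma$, the point $c(t)$ lies in the $B_3$-chart of a node $(x,p)$ with
$$s(x)\le C\rho e^t.\tag{14}$$

Follow the path in unit steps, initially using old nodes. Their exponential charts associate a point $x_j\in X$ to $c(j)$. After each step, switch to an old node within distance $3/2$. By Lemma 10(a), this switch is represented by a geodesic. It therefore moves the associated point by at most $C_\vartheta\omega$. Consequently
$$\log s(x_{j+1})\le\log s(x_j)+1+C_\vartheta\eta\,s(x_j)^\gamma .$$
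If $C_\vartheta\eta\sigma^\gamma$ is small, induction and a geometric sum give $s(x_j)\le2\rho e^j$.

Continue until $s(x_j)>a_1\sigma/10$ for the first time. At this time $s(x_j)<a_1\sigma$ and $\rho e^j\ge a_1\sigma/20$. The remaining length is thus at most $\log(60/a_1)=D_0/2$.

Perturb $x_j$ to be regular. From now on, represent the current position by a new candidate $(x_j,p)$, and after each unit step switch to a node within distance $1.1$ of that candidate. Each step moves $p$ by at most $1+C\vartheta\omega$, so $d(o_{x_j},p)$ stays below $D_0$. Inequality (14) now holds automatically. This proves the claim.

It follows that $\{\rho\le s'\le2\sigma\}$ lies in finitely many closed $B_3$-charts, so it is compact. By (13) and (14),
$$|\mathcal E'|+|\nabla\mathcal E'|\le C\vartheta\eta\,(s')^\gamma$$
on this set. Choose $\vartheta\le1/C$. On the collar the required bound holds because $\rho$ is small. $\square$

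## 7. Proofs of the main results

### Proof of Theorem B

Fix $\eta$ small, and then $\varepsilon\ll\eta$, so that Proposition 11 applies for all $\sigma\le40T_0s_*$. Start with the collar filling. Apply the proposition finitely many times, until $20T_0s_*\le\sigma\le40T_0s_*$.

By Corollary 3, the value $2s_*$ is not attained by $s$. Since $X$ is connected, $s<2s_*$ everywhere. Thus $X$ is the union of its collar and a compact set. It is complete, and $|\mathcal E|\le\eta(2s_*)^\gamma$. Since $\eta$ can be arbitrarily small, the theorem follows. $\square$

### Proof of Theorem A

Under the integral hypothesis, Lemma 1 gives $(*)$. Under the pointwise hypothesis, scale $g$ so that $\min R=1$. Let $X$ be the filling just constructed, with $\eta$ small.

A complete Riemannian orbifold of nonpositive curvature is the quotient of a complete simply connected manifold by a discrete group of isometries. This is Gromov's Cartan–Hadamard theorem for orbifolds [BH, III.$\mathcal G$.2]. Write $X=\tilde X/\Gamma$. The preimage of the collar is $\hat M\times(0,\rho_0]$, where $\hat M\to M$ is a $\Gamma$-covering.

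**Homotopy groups.** Given $\iota>0$, use (1) to choose $T$ so that truncating a positive superharmonic function at $T^m$ times its minimum removes at most a fraction $\iota$ of its integral. Put
$$f_0(y)=s(y)^m\int_{S_y}\min(\Lambda_y,T)^m .$$
Our $X$ is a $(\sigma,\eta)$-filling for every $\sigma$. Apply Proposition 4 with $\sigma=100Ts(x)/c_0$. It shows that, for small $\eta$, on each unit ball of $\tilde X$ the function $f_0$ is within relative error $2\iota$ of a function $f$ of the form (2).

Convolve $f_0$ with a fixed smooth nonnegative radial kernel supported in the unit ball, obtaining $f_1$. In $\mathbb H$ this convolution multiplies $f$ by a fixed positive constant, since $\Delta f=m(m-n)f$. By Hessian comparison, the kernel on $\tilde X$ and its first two derivatives approach their hyperbolic counterparts as $\eta\to0$. Hence, for small $\iota$ and then small $\eta$, the function $f_1$ satisfies the hypothesis of Lemma 5. It is also comparable to $s^m$.

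Thus, for $0\le k<n/2$, every $k$-sphere in $\{s\le a\}\subset\tilde X$ is null-homotopic in $\{s\le Ca\}$. For small $a$, both sets are collars over $\hat M$. So $\hat M$ is connected and $\pi_k(\hat M)=0$ for $1\le k<n/2$. In particular, $\hat M$ is the universal cover of $M$ and $\Gamma=\pi_1(M)$.

The set $\{s\ge\rho_0/2\}\subset\tilde X$ is connected and has convex boundary, so it is convex. The group $\Gamma$ acts on it properly and cocompactly. Since the curvature is uniformly negative, $\Gamma$ is word hyperbolic.

**The embedding in $S^n$.** Fix $x\in\tilde X$. Let $U\subset S_x$ be the open set of directions whose rays end on $\hat M$. The endpoint map $U\to\hat M$ is smooth. It is bijective, because exactly one ray from $x$ is asymptotic to each vertical ray of the collar.

A nonzero Jacobi field vanishing at $x$ is unbounded. A variation of collar geodesics that fixes the endpoint to first order has a bounded Jacobi field. Therefore the endpoint map has injective differential, and it is a diffeomorphism. This proves part 2.

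If $\Gamma$ is finite, then $\hat M$ is compact, so $U=S_x$. By Cartan's fixed point theorem, we may choose $x$ fixed by $\Gamma$. The diffeomorphism $S_x\to\hat M$ is then equivariant for the orthogonal action of $\Gamma$ on $T_x\tilde X$. Hence $M$ is diffeomorphic to the spherical space form $S^n/\Gamma$. This proves part 1. $\square$

### Proof of Corollary C

Interpolate $g$ to the Euclidean metric on a distant annulus. This changes the metric arbitrarily little in $C^0$, and its curvature arbitrarily little in $L^{n/2}$. The new conformal structure extends smoothly to the simply connected one-point compactification $M$.

The Sobolev and Hölder inequalities give
$$Y(M)\ge\frac{4(n-1)}{(n-2)C_g}-\|R^-\|_{L^{n/2}}-o(1)>\frac1{C_g}.$$
By Theorem A, $M$ is diffeomorphic to $S^n$. Hence $N$ is diffeomorphic to $\mathbb R^n$. $\square$
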